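\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Notation}[Proposition]{Notation}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alb}{Alb}
\newcommand\blfootnote[1]{\begingroup\renewcommand\thefootnote{}\footnote{#1}\addtocounter{footnote}{-1}\endgroup}
\title{\bf The maximal irregularity of a canonical cover is 14}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Beauville, a surface which is the image of a canonical map either has geometric genus zero or is itself a canonical surface. We prove that in the second case the canonical map is birational as soon as the irregularity is at least $15$. We also construct a surface with irregularity $14$ for which it has degree $2$, so the bound is optimal. The main tool is a count of Koszul cycles, which shows that a canonical surface with $K^2<4p_g-12$ lies on a threefold contained in all of its quadrics.
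\end{abstract}
\blfootnote{\textbf{Mathematics Subject Classification (2010):} 14J29.}
\blfootnote{\textbf{Key words:} Surfaces of general type, Canonical maps, Irregularity, Quadrics.}

\section{Introduction}
A basic problem on canonical maps is to decide how large the invariants of a surface can be when its canonical map is not birational. Let $X$ be a minimal complex surface of general type whose canonical map has degree $d$ onto a surface $\Sigma$. In 1979, A. Beauville showed that either $p_g(\Sigma)=0$, or $p_g(\Sigma)=p_g(X)$ and $\Sigma$ is the image of a birational canonical map \cite[Th\'eor\`eme 3.1]{Be1}. In the second case, if $d\ge2$, we call $X$ a \emph{canonical cover}.

Babbage's conjecture asserted that canonical covers do not exist, and the first counterexamples are in \cite{Be1}, \cite{Ca}. Unbounded sequences with $d=2$ and $q\le3$ were found by Beauville, by C. Ciliberto, R. Pardini and F. Tovena \cite{CPT}, and by Nguyen Bin \cite{N1}. The largest irregularity that we have found in the literature is $q=4$, attained by Schoen surfaces \cite{CMR}. Recently L. Borisov, C. Rito and X. Roulleau proved that $d\le8$ for every canonical cover \cite{BRR}. We refer to \cite{MP} for a survey.

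When the degree is high, the irregularity is controlled by the Bogomolov--Miyaoka--Yau inequality. This is the range $d\geq 10$, in which Nguyen Bin studied the irregularities that occur \cite{N2}. For a canonical cover the same inequality and Castelnuovo's give
\begin{equation}\label{BMY}
d(3p_g-7)\le d\deg\Sigma\le K_X^2\le 9(p_g+1-q).
\end{equation}
Hence $q\le3$ if $d\ge3$, but for $d=2$ no bound follows. When $p_g(\Sigma)=0$ there is no bound, as products of hyperelliptic curves show. Our main result is the following.

\begin{Theorem}\label{main}
Every canonical cover $X$ satisfies $q(X)\le14$. There exists a canonical cover with
$$d=2,\qquad q(X)=14,\qquad p_g(X)=45,\qquad K_X^2=256.$$
\end{Theorem}

In other words, Babbage's conjecture is true for $q\ge15$ and false for $q=14$. No assumption is made on the Albanese map or on the base locus of $|K_X|$.

The proof goes as follows. If $q(X)\ge15$, the signature theorem shows that the minimal model $S$ of $\Sigma$ has $K_S^2\le4p_g-56$. We then use the next statement.

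\begin{Theorem}\label{hull}
Let $S$ be a minimal surface of general type whose canonical map is birational onto $\Sigma$. If $K_S^2<4p_g(S)-12$, then the intersection of the quadrics containing $\Sigma$ has a three-dimensional component containing $\Sigma$.
\end{Theorem}

This was conjectured by M. Reid \cite[p.~541]{Re}. It is listed as open in \cite[Conjecture 5.33]{En}, where the known case of regular even surfaces is recalled, so we give a complete proof. As in the work of Castelnuovo, Fano, Eisenbud--Harris \cite{Ha} and Petrakiev \cite{Pe}, we study the quadrics through a finite linear section, using its monodromy. We combine this with a duality for Koszul cycles in the spirit of \cite{Gr}.

The threefold of Theorem \ref{hull} has small degree, and we deduce that $\Sigma$ is covered by curves spanning at most a $\PP^{11}$. These curves come from an irrational pencil on $X$, and an inequality for that pencil gives $q\le14$. The example is built from three copies of the Hesse pencil.

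\section{Notation and canonical double covers}
\subsection{Notation and conventions}
Varieties are complex and projective. The invariants $p_g$ and $q$ of a singular surface are those of a resolution. For a canonical cover $X$ we denote by $S$ the minimal model of $\Sigma$, and we write $p=p_g(X)=p_g(S)$, $q=q(X)$ and $\chi=\chi(\OO_X)$.

Fibrations have connected fibres. For a fibration $f\colon X\to B$ we use Fujita's theorem \cite{Fu}: the bundle $f_*\omega_{X/B}$ is nef, and it has a trivial direct summand of rank $q-g(B)$.

\subsection{Canonical covers with large irregularity}
\begin{Proposition}\label{double}
Let $X$ be a canonical cover with $q\ge15$. Then $d=2$ and $K_S^2\le4p-56$. If $\iota$ is the covering involution, one of the following holds:
\begin{enumerate}
\item[(a)] the Albanese image of $X$ is a curve, on which $\iota$ acts non-trivially;
\item[(b)] the Albanese image of $X$ is a surface, and $q(S)=0$.
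\end{enumerate}
\end{Proposition}
\begin{proof}
By \eqref{BMY} we have $d=2$. The involution acts trivially on $H^0(K_X)$ because $p_g(S)=p_g(X)$.

There is no fibration $f\colon X\to B$ with $g(B)\ge2$ and $f\iota=f$. Otherwise the anti-invariant summand of $f_*\omega_{X/B}$ would be non-zero and nef, and its twist by $\omega_B$ would have a section by Riemann--Roch.

Suppose that $\iota$ acts trivially on $1$-forms. By the above, $X$ has no fibration onto a curve of genus at least $2$, so its Albanese map is generically finite. Let $\mathcal G$ be the anti-invariant summand of the direct image of $\omega_X$ on $\Alb(S)$, and let $V^i=\{\alpha\in\operatorname{Pic}^0(S): H^i(\mathcal G\otimes\alpha)\ne0\}$. Then $\mathcal G$ is a non-zero GV-sheaf with $\chi(\mathcal G)=0$, so $V^0$ is non-empty and proper. A component of $V^0$ of codimension $i$ lies in $V^i$ (see \cite{Hac}, \cite{PP}). As $V^2$ is finite, $V^1$ has a component of dimension $q-1$. By \cite{Be2}, $X$ fibres onto a curve of genus at least $q-1$, a contradiction.

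So there is a non-zero anti-invariant $1$-form. Its wedge product with an invariant $1$-form is anti-invariant, hence zero. This gives (a) or (b).

Let $R$ be the divisorial fixed locus of $\iota$ and $a$ the Albanese map. The non-constant map $x\mapsto a(x)-a(\iota x)$ contracts $R$, so $R^2\le0$. Let $\sigma^\pm$ be the signatures of the eigenspaces of $\iota$ on $H^2(X,\mathbb R)$. The anti-invariant one is of type $(1,1)$ and orthogonal to an ample class, so $\sigma^-\le0$. The equivariant signature theorem \cite{AS} gives $\sigma^+-\sigma^-=R^2$. Thus $K_X^2-8\chi=\sigma^++\sigma^-\le0$, and
\begin{equation}\label{sign}
2K_S^2\le K_X^2\le8\chi=8(p+1-q).\qedhere
\end{equation}
\end{proof}

\section{Quadrics through a canonical surface}
In this section we prove Theorem \ref{hull}. Put $p=p_g(S)$ and $n=p-2$. Let $\Gamma\subset\PP^{n-1}$ be a general linear section of $\Sigma$ of codimension $2$. It consists of $\delta=\deg\Sigma\ge3n-1$ points in linearly general position, and
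$$e:=4n-\delta\ge5.$$
Let $A$ be the $n$-dimensional space of linear forms. We view them as functions, by dividing by a form with no zero on $\Gamma$. A product of spaces of functions means the span of the products. We use two properties of $\Gamma$.

\smallskip
\noindent\emph{Symmetry.} The monodromy group of $\Gamma$ is the full symmetric group \cite{Ha}. So each of the finitely many constructible conditions on ordered subsets of $\Gamma$ considered below holds for all subsets of a given size, or for none.

\smallskip
\noindent\emph{Residues.} There are constants $c_\gamma\ne0$ such that
\begin{equation}\label{res}
\sum_{\gamma\in\Gamma}c_\gamma\,a(\gamma)a'(\gamma)a''(\gamma)=0\qquad\text{for all }a,a',a''\in A.
\end{equation}
Indeed, on the normalization of a general hyperplane section of $\Sigma$, the canonical class is twice the hyperplane class plus an effective divisor disjoint from $\Gamma$. So \eqref{res} is the residue theorem.

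\smallskip
We assume, for a contradiction, that the points of $\Gamma$ are isolated in the scheme cut out by the quadrics through $\Gamma$. Let $Z$ be the part of this scheme supported on $\Gamma$, with coordinate ring $\OO_Z=\prod_\gamma\OO_\gamma$. By the definition of $Z$, the space $A^2\subset\OO_Z$ injects into $\C^\Gamma$.

\subsection{Koszul cycles}
\begin{Notation}
For $J\subset\Gamma$ with $m=|J|\le n-1$, let $E\subset A$ be the space of forms vanishing on $J$, and put $j=\dim E=n-m$. For distinct $x,y\in\Gamma\setminus J$, let $E_x$ and $E_{xy}$ be the spaces attached to $J\cup\{x\}$ and $J\cup\{x,y\}$.

Let $\partial$ be the Koszul differential on $\bigwedge E\otimes\OO_Z$. For $V\subset\OO_Z$, let $Z_r(E,V)$ be the space of cycles in $\bigwedge^rE\otimes V$. A cycle $\omega$ has a value $\omega(\gamma)\in\bigwedge^rE$ at each $\gamma\in J$.

Let $k$ be the least $j$ for which $\Sym^2E\to A^2$ is not injective, with $k=\infty$ if there is none. Clearly $k\ge3$.
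\end{Notation}

Unless otherwise stated, $2\le j\le n-1$. The Koszul complex is exact at the points outside $J$. An element of $\bigwedge E\otimes A$ is a cycle on $Z$ if and only if it is a cycle on $\Gamma\setminus J$.

Let $U\subset\C^{\Gamma\setminus J}$ be the orthogonal of $A$ for the form $\sum c_\gamma u(\gamma)v(\gamma)$. By \eqref{res}, it contains the elements of $A^2$ vanishing on $J$. Put $z_r=\dim Z_r(E,A)$; this is zero for $r\ge j$. Let $h_r$ be the dimension of the space of cycles in $\bigwedge^rE\otimes U$ modulo $\partial(\bigwedge^{r+1}E\otimes A)$.

\begin{Proposition}\label{count}
For $0\le r\le j+1$ we have
$$z_r+z_{j+1-r}=\binom{j+1}{r}n-\binom{j-1}{r-1}(\delta-m)+h_{r-1}.$$
In particular $h_{r-1}=h_{j-r}$.
\end{Proposition}
\begin{proof}
The cycles in $\bigwedge^sE\otimes\C^{\Gamma\setminus J}$ form a space $B_s$ of dimension $\binom{j-1}{s}(\delta-m)$. The wedge product and the $c_\gamma$ give a perfect pairing, for which $B_{r-1}^\perp=B_{j+1-r}$ and $(\bigwedge^{r-1}E\otimes U)^\perp=\bigwedge^{j+1-r}E\otimes A$. Hence
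$$\dim\big(B_{r-1}\cap({\textstyle\bigwedge^{r-1}}E\otimes U)\big)=\dim B_{r-1}-\tbinom{j}{r-1}n+z_{j+1-r}.$$
Now subtract $\dim\partial(\bigwedge^rE\otimes A)=\binom jr n-z_r$.
\end{proof}

\begin{Proposition}\label{dich}
\begin{enumerate}
\item If $j<k$, the cycles in $Z_r(E,A)$ with value zero at every point of $J$ form a space of dimension $\binom{j}{r+1}$.
\item If $j\ge k$, then $Z_1(E,A)=Z_1(E_x,A)+Z_1(E_y,A)$.
\end{enumerate}
\end{Proposition}
\begin{proof}
1. These are the cycles in $\bigwedge^rE\otimes E$. As $\Sym^2E$ injects into $A^2$, they are the elements of $\partial(\bigwedge^{r+1}E)$.

2. We claim that $\dim EA=\dim A^2-m$ whenever $j\ge k-2$, allowing $j=1$. Complete $J$ to a set of $n$ points of $\Gamma$, and let $\xi_1,\dots,\xi_n$ be the dual basis of $A$. It suffices to show that $\xi_a\xi_b\in EA$ for distinct $a,b\in J$. The space $\langle E,\xi_a,\xi_b\rangle$ has dimension at least $k$, so some non-zero quadric in these variables contains $\Gamma$. Such a quadric has no square terms. By symmetry, there is one in which $\xi_a\xi_b$ occurs, and its other monomials lie in $EA$. This proves the claim.

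So $z_1=jn-\dim EA$ is an affine function of $j$ for $j\ge k-2$. Since $Z_1(E_x,A)\cap Z_1(E_y,A)=Z_1(E_{xy},A)$, the assertion follows.
\end{proof}

Proposition \ref{count} gives $z_1\ge e-2$ for $j=2$, and $z_2\ge e-3$ for $j=3$. By Proposition \ref{dich} and symmetry, for every $\gamma\in J$:
\begin{equation}\label{start}
\text{if $j=2$ or $j=3<k$, some $\omega\in Z_{j-1}(E,A)$ has $\omega(\gamma)\ne0$.}
\end{equation}

Fix $\gamma\in J$, and let $D(E)\subset E$ be the space of values at $\gamma$ of $Z_1(E,A)$. It is non-zero by \eqref{start}. It is not contained in $E_x$, since by symmetry it would then vanish on all of $\Gamma$. In particular $D(E_x)\not\subset D(E_y)$ for $j\geq3$, and induction gives
\begin{equation}\label{span}
\dim D(E)\ge j-1,\qquad\text{and}\qquad\dim\big(D(E_x)+D(E_y)\big)\ge j-1\ \text{ if }j\ge3.
\end{equation}
For $J=\{\gamma\}$, the space $D(E)$ consists of the differentials at $\gamma$ of the quadrics through $\Gamma$. Therefore
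$$\OO_\gamma\cong\C[t]/(t^\ell)$$
with $\ell\ge1$ independent of $\gamma$. If $\ell\ge2$ and $\gamma\in J$, then $E$ generates the ideal $(t)$: otherwise, by symmetry, every form vanishing at $\gamma$ would lie in $(t^2)$. In that case $D(E)$ is the kernel of $E\to(t)/(t^2)$.

We fix a linear form $\int$ on $\OO_Z$ which is non-zero on each socle $\C t^{\ell-1}$, and a subspace $G\subset\OO_Z$ with
\begin{equation}\label{trio}
\textstyle\int A\cdot A\cdot G=0.
\end{equation}
If $\ell=1$, we take $\int u=\sum c_\gamma u(\gamma)$ and $G=A$. If $\ell\ge2$, we take any such form and let $G$ be the orthogonal of $A^2$. Another choice of $\int$ multiplies $G$ by a unit, so symmetry applies to $G$ as well.

\subsection{Lifts}
A \emph{lift} at $\gamma\in J$ is a linear map $\lambda\colon E\to\OO_\gamma$ whose image contains a unit and such that $t\lambda(l)=l$ in $\OO_\gamma$ for all $l\in E$. For $\ell=1$ this is just a non-zero linear form on $E$. Let $\partial_\lambda$ be the Koszul differential of $\lambda$, so that $\partial=t\partial_\lambda$ at $\gamma$. We say that $\lambda$ \emph{closes} $\omega$ if $\partial_\lambda\omega=0$.

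For a cycle $\omega$ we have $\partial_\lambda\omega\in t^{\ell-1}\bigwedge E$. Two lifts differ by $t^{\ell-1}\phi$ with $\phi\in E^*$, and then the two elements $\partial_\lambda\omega$ differ by $t^{\ell-1}$ times the contraction of $\omega(\gamma)$ with $\phi$. The values of the closed elements of $\bigwedge E\otimes\OO_\gamma$ form the exterior algebra of $\ker(\lambda\bmod t)$. For $\ell\ge2$ this kernel is $D(E)$, and every cycle has its value in $\bigwedge D(E)$.

If $\lambda$ closes $Z_1(E,A)$, then $\ker(\lambda\bmod t)=D(E)$ by \eqref{span}. Hence $\lambda$ restricts to a lift on each $E_x$. Moreover:
\begin{itemize}
\item[(U)] if $\lambda+t^{\ell-1}\phi$ closes a subspace of $Z_1(E,A)$ whose values span $D(E)$, then $\phi$ vanishes on $D(E)$, so $\lambda+t^{\ell-1}\phi=(1+ct^{\ell-1})\lambda$ with $c\in\C$.
\end{itemize}

\begin{Proposition}\label{Gvalues}
If $\ell\ge2$, the values of $Z_r(E,G)$ form a subspace of codimension at most $h_{r-1}$ in $\bigoplus_{\gamma\in J}\bigwedge^rD_\gamma$, where $D_\gamma$ is the space $D(E)$ at $\gamma$.
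\end{Proposition}
\begin{proof}
We use the perfect pairing on $\bigwedge E\otimes\OO_Z$ given by $\int$. A linear form on the direct sum, composed with the value map, is the pairing with some $\rho\in\bigwedge^{j-r}E\otimes\OO_Z$ supported in the socles at $J$. If it kills $Z_r(E,G)$, then $\rho=u+\partial v$ with $u\in\bigwedge^{j-r}E\otimes A^2$.

Since $\ell\ge2$, the cycle $u$ vanishes at the points of $J$, so it defines a cycle in $\bigwedge^{j-r}E\otimes U$. If this lies in $\partial(\bigwedge E\otimes A)$, the same is true of $u$ on $Z$. Then $\rho$ is a boundary, and the linear form is zero. Thus the codimension is at most $h_{j-r}=h_{r-1}$.
\end{proof}

\begin{Proposition}\label{lift}
For $2\le j\le n-1$ and $\gamma\in J$, there is a lift at $\gamma$ which closes $Z_1(E,A)$, and which also closes $Z_1(E,G)$ if $j<k$.
\end{Proposition}
\begin{proof}
We use induction on $j$. The letter $V$ stands for $A$ or $G$.

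\smallskip
\noindent\emph{Step 1: the cases $j=2$ and $j=3<k$.} Take $\omega$ as in \eqref{start}. Some lift closes it. For $\ell=1$, this holds because $\omega(\gamma)$ is decomposable. For $\ell\ge2$, the value $\omega(\gamma)$ spans $\bigwedge^{j-1}D(E)$, and $\partial_\lambda^2=0$ gives $\partial_\lambda\omega\in t^{\ell-1}\bigwedge^{j-2}D(E)$ for any lift; so $\lambda$ can be corrected.

Let $\sigma\in Z_1(E,V)$. The product $\omega\wedge\sigma$ is a cycle of top degree, so it is supported in the socles at $J$. If $V=G$, it is zero by \eqref{trio}, because $A$ maps onto $\C^J$. If $V=A$ and $\ell\ge2$, it is a quadric through $\Gamma$, so it is again zero on $Z$. Hence $\omega\cdot\partial_\lambda\sigma=0$, and $\partial_\lambda\sigma=0$.

\smallskip
\noindent\emph{Step 2: gluing.} Let $j\ge3$. The inductive hypothesis gives lifts on $E_x$ and $E_y$. On $E_{xy}$ they differ by a unit $1+ct^{\ell-1}$, by (U) if $j\ge4$ and trivially if $j=3$. After rescaling one of them, they glue to a lift $\lambda$ on $E$. If $j\ge k$, we conclude by Proposition \ref{dich}.

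From now on $4\le j<k$. For a third point $x'\notin J$, the lift $\lambda$ closes $Z_1(E_{xx'},A)+Z_1(E_{yx'},A)$. By \eqref{span}, (U) and induction, it closes $Z_1(E_{x'},V)$.

It follows that $\lambda$ closes $Z_r(E,V)$ for every $r\ge2$. Indeed, the contraction of a cycle $\omega$ with evaluation at any $x'\notin J$ lies in $Z_{r-1}(E_{x'},V)$, and so is closed by induction on $r$. These evaluations span $E^*$, so all contractions of $\partial_\lambda\omega$ vanish.

\smallskip
\noindent\emph{Step 3: an orthogonality relation.} Choose such a lift at every $\gamma\in J$, and put $D_\gamma=\ker(\lambda\bmod t)$. For $\sigma\in Z_1(E,V)$, write $\partial_\lambda\sigma=w_\gamma(\sigma)t^{\ell-1}$ at $\gamma$. Let $\mathcal C_V\subset\C^J$ be the image of $\sigma\mapsto w(\sigma)$. The lifts are unique up to units, so symmetry applies to these spaces. Suppose that
$$s=\max(\dim\mathcal C_A,\dim\mathcal C_G)>0.$$
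If $\dim\mathcal C_G=s$, put $\mathcal C=\mathcal C_G$ and $V'=A$. Otherwise $\ell\ge2$, and we put $\mathcal C=\mathcal C_A$ and $V'=G$. By symmetry, any $s$ coordinates are independent on $\mathcal C$.

Let $w=w(\sigma)\in\mathcal C$, and let $\omega\in Z_{j-1-r}(E,A)$ and $\omega'\in Z_r(E,V')$ be closed at all points of $J$. The top degree cycle $\omega\wedge\omega'\wedge\sigma$ vanishes outside $J$. Applying $\partial_\lambda$ shows that at $\gamma\in J$ it is $w_\gamma t^{\ell-1}$ times the coefficient of $\omega(\gamma)\wedge\omega'(\gamma)$ in a generator of $\bigwedge^{j-1}D_\gamma$. So \eqref{trio} gives
\begin{equation}\label{orth}
\sum_{\gamma\in J}w_\gamma\,\langle\omega(\gamma),\omega'(\gamma)\rangle_\gamma=0,
\end{equation}
for fixed perfect pairings between $\bigwedge^{j-1-r}D_\gamma$ and $\bigwedge^rD_\gamma$.

Let $X_r$ and $X'_r$ be the spaces of values on $J$ of $Z_r(E,A)$ and $Z_r(E,V')$. We estimate in two ways the number
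$$N=\sum_{r\text{ even}}\big(\dim X_{j-1-r}+\dim X'_r\big).$$

\smallskip
\noindent\emph{Step 4: a lower bound.} Put $h=\sum_{r\text{ even}}h_{r-1}$. Summing Proposition \ref{count} over even $r$, and using Proposition \ref{dich}, we get
$$\sum_{r\text{ even}}\big(\dim X_{j-1-r}+\dim X_r\big)\ge2^{j-2}(m+e-4)+h.$$
If $V'=G$, Proposition \ref{Gvalues} gives
$$\sum_{r\text{ even}}\dim X_r'\ge2^{j-2}m-h\ge\sum_{r\text{ even}}\dim X_r-h.$$
In both cases $N\ge2^{j-2}(m+1)$.

\smallskip
\noindent\emph{Step 5: an upper bound.} A general $w\in\mathcal C$ has no zero coordinate. So for even $r\ne j-2$, relation \eqref{orth} gives
$$\dim X_{j-1-r}+\dim X'_r\le\tbinom{j-1}{r}m.$$

It remains to treat $r=j-2$. Let $X^\circ\subset\bigoplus D_\gamma$ be the space of values of the closed cycles in $Z_1(E,A)$. It has codimension at most $s$ in $X_1$. Let $Y$ be the span of the products of elements of $\mathcal C$ and of $X^\circ$. By \eqref{orth}, $\dim Y+\dim X'_{j-2}\le(j-1)m$. We claim that
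\begin{equation}\label{gain}
\dim Y\ge\dim X_1-\tbinom{j-1}{2}.
\end{equation}

Let $\nu(i)$ be the dimension of the projection of $X^\circ$ to $i$ summands. By symmetry, $\nu$ is well defined and concave, and $\nu(1)=j-1$ by \eqref{span}. Choose $s-1$ points of $J$. Then $Y$ maps onto the sum of the corresponding $D_\gamma$, and some $w\in\mathcal C$ vanishes exactly at these points. Hence
$$\dim Y\ge(s-1)(j-1)+\nu(m-s+1).$$
If the last $s-1$ increments of $\nu$ are all less than $j-1$, we get $\dim Y\ge\nu(m)+s-1\ge\dim X_1-1$. Otherwise concavity gives $\dim Y=(j-1)m$. By general position $\dim EA\ge n+j-1$, so
$$\dim X_1=jn-\dim EA-\tbinom j2\le(j-1)m+\tbinom{j-1}{2}.$$
This proves \eqref{gain}.

Therefore $N\le2^{j-2}m+\binom{j-1}{2}$. As $\binom{j-1}{2}<2^{j-2}$, this contradicts Step 4. So $s=0$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{hull}}
Apply Proposition \ref{lift} with $J=\{\gamma\}$. The assignment $l\mapsto t\lambda(l)\in\C[t]/(t^{\ell+1})$ defines a subscheme of $\PP^{n-1}$ of length $\ell+1$ at $\gamma$. Every quadric through $\Gamma$ comes from $Z_1(E,A)$, so it vanishes on this subscheme. This contradicts the definition of $\ell$.

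So the quadrics through $\Gamma$ contain a curve through each of its points. Since $\Gamma$ is a general section, the intersection of the quadrics through $\Sigma$ has a component $T\supset\Sigma$ of dimension at least $3$. Its Hilbert function satisfies
\begin{equation}\label{hilb}
h_T(2)=h_\Sigma(2)\le h^0(2K_S)\le K_S^2+p+1.
\end{equation}
If $\dim T\ge4$, hyperplane sections would give $h_T(2)\ge5p-10$, which is too large. \qed

\section{Curves with small linear span}
The use of the minimal model program in the next proof follows M. Mella's study of threefolds of small degree \cite{Me}.

\begin{Proposition}\label{curves}
Let $S$ be a minimal surface of general type whose canonical map is birational onto $\Sigma$. If $K_S^2\le4p_g(S)-56$, then $\Sigma$ is covered by curves whose linear spans have dimension at most $11$.
\end{Proposition}
\begin{proof}
We keep the notation $p,n,\delta,T$. Castelnuovo's inequality gives $p\ge49$. Put $\tau=\deg T$. Hyperplane sections give $h_T(2)\ge3p-3+\min(\tau,2p-7)$, so \eqref{hilb} yields
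$$\tau\le2n-48.$$
By Castelnuovo's bound, a general curve section of $T$ has arithmetic genus at most $\tau-n+1<\delta$. Hence $T$ is smooth at the general point of $\Sigma$. If $H$ is the hyperplane class on a resolution of $T$, the same bound gives
\begin{equation}\label{genus}
(K+2H)H^2\le2\tau-2n.
\end{equation}

It suffices to find a rational map from $T$ onto a curve whose general fibre spans at most a $\PP^{11}$. Such a map is defined at the general point of $\Sigma$. It is not constant on $\Sigma$, which is non-degenerate, so its fibres cut out the required curves.

By \eqref{genus}, $(K+H)H^2<0$, so $K+H$ is not pseudo-effective. We run the minimal model program for $K+H$, with $H$ a general hyperplane section \cite{KM}. As $H$ moves, it is never contracted; the threefold remains terminal and the pair remains canonical. We reach a Mori fibre space $T'\to W$ on which $-(K+H)$ is relatively ample.

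\smallskip
\noindent\emph{Case 1: $W$ is a point.} Then $-K$ is numerically $\lambda H$ with $\lambda>1$. A $\mathbb Q$-factorial terminal Fano threefold of Picard number one has $(-K)^3\le64$ (see \cite{Na}, \cite{Pr}). The surface $H$ is a del Pezzo surface with Du Val singularities. Vanishing and Riemann--Roch on it give $p\le2+\lambda H^3/2<34$, which is impossible.

\smallskip
\noindent\emph{Case 2: $W$ is a curve.} On a general fibre, $H$ is nef and $-K-H$ is ample. So $H^2\le-KH\le K^2\le9$ there, and $h^0(H)\le10$. We are done.

\smallskip
\noindent\emph{Case 3: $W$ is a surface.} The general fibre maps to a line. Resolving the map from $W$ to the Grassmannian, we get a smooth surface $Y$, a globally generated bundle $\mathcal E$ of rank $2$ on it, and a birational morphism $\PP(\mathcal E)\to T$ given by $H=\OO(1)$. Put $c=c_1(\mathcal E)$, $c_2=c_2(\mathcal E)\ge0$ and $\kappa=-K_Yc$. Then $\tau=c^2-c_2$, and \eqref{genus} gives
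\begin{equation}\label{kappa}
2n\le\tau-c_2+\kappa,\qquad\text{so}\qquad\kappa\ge c_2+48.
\end{equation}
In particular $Y$ is ruled.

The strict transform $S'$ of $\Sigma$ has class $aH+L$, with $L$ pulled back from $Y$. We have $a\ge2$ because $S$ is not ruled. Also $a\ne2$, because the canonical map of a double cover of a ruled surface factors through the cover. So $a\ge3$.

We claim that $\kappa>\frac3{16}c^2$. If not, then $4c_2<c^2$, and Bogomolov's theorem gives a sequence
$$0\to\OO_Y(M')\to\mathcal E\to\mathcal I\otimes\OO_Y(M)\to0,$$
where $\mathcal I$ has finite colength, $MM'\le c_2$, and $x:=Mc/c^2\in[0,\frac12]$. By the Hodge index theorem,
$$x(1-x)c^2\le MM'\le c_2<\tfrac3{16}c^2,$$
so $x<\frac14$. The sequence defines an irreducible surface of class $H-M'$, birational to $Y$ and thus different from $S'$. Hence $0\le S'(H-M')c=aMc+Lc$, and
$$\delta=a\tau+Lc\ge a(\tau-Mc)\ge3(\tau-Mc).$$
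On the other hand $\delta<4n\le2\tau-2c_2+2\kappa$. Therefore $c^2+c_2<3Mc+2\kappa$, which gives $1+x(1-x)<3x+\frac38$. This is false for $0\le x<\frac14$, and the claim follows.

So $K_Y+\frac3{16}c$ is not pseudo-effective. Contracting $(-1)$-curves on which it is negative, we reach $\PP^2$ or a $\PP^1$-bundle. In the first case the image of $c$ has degree at most $15$, so $\kappa\le45$, against \eqref{kappa}. In the second case a general fibre $R$ has $cR<\frac{32}{3}$. Then $h^0(R,\mathcal E)=cR+2\le12$, and the surfaces $\PP(\mathcal E|_R)$ are the fibres of the required map.
\end{proof}

\section{The bound on the irregularity}
In this section we suppose that $X$ is a canonical cover with $q\ge15$, and we derive a contradiction. By Propositions \ref{double} and \ref{curves}, $X$ is covered by irreducible curves $\Phi$ such that the restriction of $H^0(K_X)$ to $\Phi$ has dimension at most $12$.

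\subsection{An irrational pencil}
In case (a) of Proposition \ref{double}, let $f\colon X\to B$ be the Albanese fibration.

In case (b), the $1$-forms generate a bundle of rank $2$ on the normalization of a general $\Phi$, and a general $1$-form $\eta_0$ is a nowhere vanishing section of it. So the kernel of $\eta\mapsto(\eta_0\wedge\eta)|_\Phi$ is spanned by $\eta_0$ and the forms vanishing along $\Phi$. Hence at least $q-13\ge2$ independent $1$-forms vanish along $\Phi$. Thus $\Phi$ maps into a translate of an abelian subvariety of $\Alb(X)$ of codimension at least $2$, which is independent of the general $\Phi$. The map to the quotient gives a fibration $f\colon X\to B$ with general fibre $\Phi$.

In both cases $B$ has genus $b\ge2$, and $\iota$ induces a non-trivial involution on it. Let $\pi\colon B\to B'$ be the quotient; the genus of $B'$ is $b'=q(S)$. A smooth model $\widetilde S$ of $S$ has a fibration $f'\colon\widetilde S\to B'$ with the same general fibre $F$. Since the canonical map of $S$ is birational, $F$ is non-hyperelliptic of genus $g\ge3$. Put
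$$\mathcal F=f_*\omega_{X/B},\qquad \chi_f=\deg\mathcal F,\qquad u=q-b,\qquad\mathcal A=f'_*\omega_{\widetilde S}.$$
Then $\chi=(g-1)(b-1)+\chi_f$ and $p=g(b-1)+\chi_f+u$. Moreover $h^0(\mathcal A)=p$ and $h^1(\mathcal A)=0$. So the inclusion $\pi^*\mathcal A\subset\mathcal F\otimes\omega_B$ has colength
\begin{equation}\label{col}
\Delta=2g(1-b')-\chi_f-2u\ge0.
\end{equation}

Let $\mathcal R$ be the image of $\Sym^2\mathcal F$ in $f_*\omega_{X/B}^{\otimes2}$, and $\mathcal R'$ the image of $\Sym^2\mathcal A$ in $f'_*\omega_{\widetilde S}^{\otimes2}$. Both have rank $3g-3$, and $\mathcal R$ is nef. The inclusion $\pi^*\mathcal R'\subset\mathcal R\otimes\omega_B^{\otimes2}$ has colength at most $(g+1)\Delta$. Also $\chi(\mathcal R')\le h^0(2K_S)\le5\chi+q-b'$ by \eqref{sign}. Therefore
\begin{equation}\label{ineq}
10\chi+2(q-b')\ge\deg\mathcal R+12(g-1)(b-1)+6(g-1)(1-b')-(g+1)\Delta.
\end{equation}
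If $b'\ge1$, then \eqref{col} forces $b'=1$ and $\Delta=\chi_f=u=0$, and \eqref{ineq} gives $g\le2$. So $b'=0$. Now $\chi_f\le2g$, and \eqref{ineq} becomes
\begin{equation}\label{final}
(9-g)\chi_f-\deg\mathcal R+2g^2-2g+4\ \ge\ 2(g-2)q+4u\ \ge\ 30(g-2).
\end{equation}

\subsection{The genus of the fibres}
Write $\mathcal A=\bigoplus_{i=1}^g\OO_{\PP^1}(a_i)$. The number $v$ of non-negative $a_i$ is the dimension of the restriction of $H^0(K_X)$ to $F$.

We have $v\le12$. In case (b) this is clear. In case (a), $\max(a_i+1)\ge p/g\ge b-1\ge14$. So $H^0(K_X)$ would restrict to a space of dimension at least $14$ on a general $\Phi$ dominating $B$. Hence $\Phi$ is a fibre.

Since $\pi_*\OO_B=\OO\oplus\OO(-b-1)$ and $h^0(\pi^*\mathcal A)\le p=h^0(\mathcal A)$, every $a_i$ is at most $b$. The bundle $\mathcal F\otimes\omega_B$ has a globally generated summand $\omega_B^{\oplus u}$, to which $\pi^*\OO(b)$ has no non-zero map. So at most $v-u$ of the $a_i$ equal $b$. Consequently
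$$g(b-1)+u\le p\le12(b+1)-u.$$
This gives $(g-12)(b-1)\le24-2u<2(14-u)\le2(b-1)$, and so $g\le13$.

We now bound the left-hand side of \eqref{final}. For $g=3$ we have $\mathcal R=\Sym^2\mathcal F$. For $g=4$, the bundle $\mathcal R$ is the quotient of $\Sym^2\mathcal F$ by a line bundle of degree at most $2\chi_f$. Using $0\le\chi_f\le2g$ we obtain:
$$
\begin{tabular}{|c|c|c|}
\hline
$g$&$\deg\mathcal R$&left-hand side of \eqref{final} is at most\\
\hline
$3$&$=4\chi_f$&$28$\\
\hline
$4$&$\ge3\chi_f$&$44$\\
\hline
$5\le g\le9$&$\ge0$&$16g+4$\\
\hline
$10\le g\le13$&$\ge0$&$2g^2-2g+4$\\
\hline
\end{tabular}
$$
Each entry of the last column is less than $30(g-2)$. This contradiction proves the first assertion of Theorem \ref{main}.

\section{Construction of a surface with $d=2$ and $q=14$}
\subsection{A family of abelian threefolds}
Let $C_\mu$ be the Hesse cubic $x_0^3+x_1^3+x_2^3=3\mu x_0x_1x_2$, with origin $(0:1:-1)$. Its points of order $2$ are the points $(a:1:1)$ with $a^3+2=3\mu a$. On $C_{\mu_1}\times C_{\mu_2}\times C_{\mu_3}$ consider the symmetric ample divisor
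$$\theta=x_0y_0z_0+x_1y_1z_1+x_2y_2z_2=0.$$
It is preserved by a group of $27$ translations. This group is generated by the simultaneous cyclic permutation of the coordinates and by the maps
$$(x_i,y_i,z_i)\mapsto(\alpha^ix_i,\beta^iy_i,\gamma^iz_i),\qquad \alpha^3=\beta^3=\gamma^3=\alpha\beta\gamma=1.$$
So it descends to a principal polarization on the quotient $P$.

At the $64$ points of order at most $2$, the values of $\theta$ are $0$ ($28$ times), $2$ ($9$ times), and the $27$ numbers $abc+2$, where $a,b,c$ are roots of the three cubic equations. Up to units, the last $36$ values are the even theta constants of $P$.

For general fixed $\mu_2,\mu_3$, the nine numbers $a=-2/(bc)$ are distinct and give distinct values of $\mu_1$. Indeed, $a\ne a'$ give the same value exactly when $aa'(a+a')=2$, that is, when
$$(bb')^2(cc')^2=-4(bc+b'c').$$
This is not an identity. That is clear if $b=b'$ or $c=c'$. Otherwise the right-hand side is not the product of a function of $\mu_2$ and a function of $\mu_3$.

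Hence the product $\chi_{18}$ of the even theta constants, a modular form of weight $18$, vanishes to order one along a divisor of tridegree $(9,9,9)$ in $(\PP^1)^3$. The double cover of $(\PP^1)^3$ defined by $\sqrt{\chi_{18}}$ has a branch divisor of even degrees, so these degrees are all at least $10$. Restricting to a general curve of tridegree $(1,1,1)$, we obtain a double cover $\pi\colon B\to\PP^1$ with at least $30$ branch points. So $B$ has genus $b\ge14$.

\subsection{The surface and its canonical map}
We use Serre's criterion \cite{LRZ}: a principally polarized abelian threefold with $\chi_{18}\ne0$, twisted by the quadratic character of $\sqrt{\chi_{18}}$, is the Jacobian of a smooth plane quartic over the ground field. This gives a quartic over $\C(\PP^1)$ whose Jacobian is the twist of $P$ by $\pi$. Let $f\colon X\to B$ be the relatively minimal model of its base change to $B$, and let $\iota$ be the covering involution. The surface $X$ is minimal and of general type.

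The Hesse pencil is semistable with Hodge bundle $\OO_{\PP^1}(1)$, and Hodge bundles are invariant under isogeny. So $f_*\omega_{X/B}=\pi^*\OO(1)^{\oplus3}$, and $q(X)=b$. Because of the twist, $\iota$ acts on this bundle by the opposite of the pull-back action. The same is true on $\omega_B=\pi^*\OO(b-1)$. Therefore
$$H^0(K_X)=H^0(B,\pi^*\OO(b))^{\oplus3}=H^0(\PP^1,\OO(b))^{\oplus3},$$
and $\iota$ acts trivially on this space.

These sections embed the general fibre of $X/\iota\to\PP^1$ and separate its fibres. So $X$ is a canonical cover with $d=2$ and $q(X)\ge14$. By the first part of Theorem \ref{main}, $b=14$, and hence $p_g(X)=45$.

Finally, \eqref{BMY} gives $K_X^2\ge256$. The fixed curves of $\iota$ lie in fibres of $f$, so the proof of \eqref{sign} applies and gives $K_X^2\le8\chi=256$. This completes the proof of Theorem \ref{main}.

\begin{thebibliography}{99}
\bibitem{AS} {\sc Atiyah, M. F., and Singer, I. M.} The index of elliptic operators III. {\em Ann. of Math. 87} (1968), 546--604.
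\bibitem{Be1} {\sc Beauville, A.} L'application canonique pour les surfaces de type g\'en\'eral. {\em Invent. Math. 55} (1979), 121--140.
\bibitem{Be2} {\sc Beauville, A.} Annulation du $H^1$ pour les fibr\'es en droites plats. In {\em Complex algebraic varieties}, Lecture Notes in Math. 1507. Springer, 1992, pp.~1--15.
\bibitem{BRR} {\sc Borisov, L., Rito, C., and Roulleau, X.} Non-existence of quintic surfaces with 20 cusps and of canonical maps of degree 9 in Beauville's second case. arXiv:2611.37911.
\bibitem{Ca} {\sc Catanese, F.} Babbage's conjecture, contact of surfaces, symmetric determinantal varieties and applications. {\em Invent. Math. 63} (1981), 433--465.
\bibitem{CMR} {\sc Ciliberto, C., Mendes Lopes, M., and Roulleau, X.} On Schoen surfaces. {\em Comment. Math. Helv. 90} (2015), 59--74.
\bibitem{CPT} {\sc Ciliberto, C., Pardini, R., and Tovena, F.} Prym varieties and the canonical map of surfaces of general type. {\em Ann. Scuola Norm. Sup. Pisa 29} (2000), 905--938.
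\bibitem{En} {\sc Enokizono, M.} Slope inequality of fibered surfaces, Morsification conjecture and moduli of curves. arXiv:2307.04311.
\bibitem{Fu} {\sc Fujita, T.} On K\"ahler fiber spaces over curves. {\em J. Math. Soc. Japan 30} (1978), 779--794.
\bibitem{Gr} {\sc Green, M.} Koszul cohomology and the geometry of projective varieties. {\em J. Differential Geom. 19} (1984), 125--171.
\bibitem{Hac} {\sc Hacon, C. D.} A derived category approach to generic vanishing. {\em J. Reine Angew. Math. 575} (2004), 173--187.
\bibitem{Ha} {\sc Harris, J.}, with {\sc Eisenbud, D.} {\em Curves in projective space}. Presses de l'Universit\'e de Montr\'eal, 1982.
\bibitem{KM} {\sc Koll\'ar, J., and Mori, S.} {\em Birational geometry of algebraic varieties}. Cambridge Univ. Press, 1998.
\bibitem{LRZ} {\sc Lachaud, G., Ritzenthaler, C., and Zykin, A.} Jacobians among abelian threefolds: a formula of Klein and a question of Serre. {\em Math. Res. Lett. 17} (2010), 323--333.
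\bibitem{Me} {\sc Mella, M.} \#-minimal models of uniruled 3-folds. {\em Math. Z. 242} (2002), 687--707.
\bibitem{MP} {\sc Mendes Lopes, M., and Pardini, R.} On the degree of the canonical map of a surface of general type. arXiv:2103.01912.
\bibitem{Na} {\sc Namikawa, Y.} Smoothing Fano 3-folds. {\em J. Algebraic Geom. 6} (1997), 307--324.
\bibitem{N1} {\sc Nguyen Bin.} Some infinite sequences of canonical covers of degree 2. {\em Adv. Geom. 21} (2021), 143--148.
\bibitem{N2} {\sc Nguyen Bin.} Some algebraic surfaces with canonical map of degree 10, 12, 14. arXiv:2207.04275.
\bibitem{PP} {\sc Pareschi, G., and Popa, M.} GV-sheaves, Fourier--Mukai transform, and generic vanishing. {\em Amer. J. Math. 133} (2011), 235--271.
\bibitem{Pe} {\sc Petrakiev, I.} A step in Castelnuovo theory via Gr\"obner bases. {\em J. Reine Angew. Math. 619} (2008), 49--73.
\bibitem{Pr} {\sc Prokhorov, Yu. G.} The degree of $\mathbb Q$-Fano threefolds. {\em Sb. Math. 198} (2007), 1683--1702.
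\bibitem{Re} {\sc Reid, M.} $\pi_1$ for surfaces with small $K^2$. In {\em Algebraic geometry}, Lecture Notes in Math. 732. Springer, 1979, pp.~534--544.
\end{thebibliography}
\end{document}
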